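\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Rib}{\operatorname{Rib}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{Exact Values of the Ribbonlength of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{ribbonlength, folded ribbon knot, bridge index, knot cobordism}
\subjclass[2020]{57K10}

\begin{abstract}
The ribbonlength of a knot is the infimal length of a strip of paper of width one that can be tied into the knot and pressed flat.
Many upper bounds are known, but the value itself has been unknown for every nontrivial knot.
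We determine it for infinitely many knots of each bridge index $b(K)\ge2$.
We prove that
$$\Rib(K)=2\sqrt3\,b(K)$$
for torus knots $T(p,q)$ with $q$ large compared with $p$, for two-bridge knots of large slice genus, and for random plats with probability tending to one.
The main step shows that a knot of ribbonlength less than $2\sqrt3\,k$ lies within bounded cobordism distance of a connected sum of knots of bridge index less than $k$.
The method combines compactness with a second-order analysis of nearly degenerate ribbons.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A knot tied in a strip of paper can be pressed flat, and one may ask how long the strip has to be.
Kauffman~\cite{K} turned this question into a knot invariant, a two-dimensional relative of ropelength.
We use the following form of the definitions in~\cite{DHLM,DKTZ}, with the width normalized to $1$.

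\begin{definition}
Let $B$ be the quotient of the strip $\R\times[0,1]$ by a translation or a glide reflection of length $L$.
A {\it folded ribbon\/} of length $L$ is a pair of continuous maps $f:B\to\R^2$ and $z:B\to\R$ such that:
\begin{enumerate}
\item finitely many disjoint segments, the {\it fold lines}, join the two sides of the strip, and $f$ is isometric on each piece between them;
\item $(f,z):B\to\R^3$ is an embedding.
\end{enumerate}
The {\it ribbonlength\/} $\Rib(K)$ is the infimum of the lengths of folded ribbons whose core represents the knot $K$.
\end{definition}

The function $z$ only records which layers lie above which, so (2) expresses the usual consistency of the crossing information.

The {\it ribbonlength problem\/} asks for the value of $\Rib(K)$, and most work on it has given upper bounds.
Improving on Tian~\cite{T} and Denne~\cite{D}, Kim, No and Yoo~\cite{KNY2} proved
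$$\Rib(K)\le 2.5\,c(K)+1,$$
where $c(K)$ is the crossing number, and Yoo~\cite{Y2} lowered the coefficient.
For special families one has $\Rib(T(p,q))\le 2q$ when $p<q$~\cite{DHLM}, $\Rib(T(2,q))\le q+3$~\cite{CDPP}, and $\Rib(K)\le 2c(K)+2$ for two-bridge knots~\cite{KNY1}.
Denne and Patterson~\cite{DP} found that
$$\Rib(T(2,q))\le 8\sqrt3$$
for all odd $q$, so the crossing number does not govern the answer.

Exact values are much scarcer.
Schwartz~\cite{S} found the shortest paper M\"obius band, and Montgomery and Schwartz~\cite{MS} the shortest twisted paper cylinder.
Both have unknotted cores.
On the basis of~\cite{S}, Yoo~\cite{Y1} gives the value $2\sqrt3$ for the Hopf link.
As far as we know, the ribbonlength has not been determined for any nontrivial knot.

In this paper we solve the ribbonlength problem for almost all knots of each bridge index, in the following senses.

\begin{theorem}\label{thm:main}
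\begin{enumerate}
\item For each $p\ge2$ there is $q_0$ such that every torus knot $T(p,q)$ with $q\ge q_0$ satisfies
$$\Rib(T(p,q))=2\sqrt3\,p.$$
\item There is $g_0$ such that every two-bridge knot of smooth slice genus at least $g_0$ has ribbonlength $4\sqrt3$.
\item Let $k\ge2$. Let $K$ be the plat closure of a uniformly random word of length $m$ in $\sigma_1^{\pm1},\dots,\sigma_{2k-1}^{\pm1}$, conditioned to be a knot.
Then $\Rib(K)=2\sqrt3\,k$ with probability tending to $1$ as $m\to\infty$.
\end{enumerate}
\end{theorem}

The lower bounds come from a restriction on all knots that can be tied in a short strip.
The {\it cobordism distance\/} of two knots is the least genus of a connected smooth oriented cobordism between them.

\begin{theorem}\label{thm:structure}
For each $k\ge2$ there is a constant $C_k$ with the following property.
Every knot $K$ with $\Rib(K)<2\sqrt3\,k$ lies within cobordism distance $C_k$ of a connected sum of knots of bridge index at most $k-1$.
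\end{theorem}

The threshold in Theorem~\ref{thm:structure} has no error term.
This is what makes the values in Theorem~\ref{thm:main} equalities rather than limits.
The proof uses compactness and gives no numerical value for $C_k$, $q_0$ or $g_0$.
Some largeness assumption is needed, since the trefoil has ribbonlength at most $3\sqrt3$~\cite{Y1}.
Its exact value remains open.

Several ideas are borrowed.
The construction adapts Hennessey's escape accordion~\cite{H}, which was applied to knots in~\cite{DP}.
Bounding length by distances between ends of rulings follows~\cite{MS,S}.
Lemma~\ref{lem:basic}(d) is a form of the weak reduction used in thin position.
The use of band moves and of the Upsilon invariant to detect full twists follows Feller and Krcatovich~\cite{FK}.

Section~\ref{sec:pre} introduces rulings and two-layer links, and Section~\ref{sec:construction} gives the upper bound.
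Section~\ref{sec:limit} shows that a sequence violating Theorem~\ref{thm:structure} must degenerate in a specific way.
Section~\ref{sec:lower} rules out this degeneration, and Section~\ref{sec:exact} deduces Theorem~\ref{thm:main}.

\section{Preliminary}\label{sec:pre}

\subsection{Rulings}\

By a partition of unity we may take $z$ smooth on each piece, with the two pieces at each fold line meeting at a nonzero angle in $\R^3$.
We lift $f$ to the strip, where it is $1$-Lipschitz.
Interpolating between consecutive fold lines, we fill the strip with disjoint segments from $(p(t),0)$ to $(q(t),1)$, where $p$ and $q$ increase and $p+q=2t$.
We call $t$ the {\it time}, and we call both the segment and its image $S(t)$ a {\it ruling}.
The ends $P(t)=f(p(t),0)$ and $Q(t)=f(q(t),1)$ are $2$-Lipschitz.

Put $\tan\varphi=q-p$.
Then $S(t)$ has length $\sec\varphi$, and the component of $P'$ along it has size $p'|\sin\varphi|$.
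Let $\psi$ be the angle between $S(t)$ and a fixed direction.
Since $f$ is isometric on each piece and $\varphi'=(q'-p')\cos^2\varphi$, we have
\begin{equation}\label{eq:turn}
|\psi'|=|\varphi'|\le2,\qquad |\psi'|\le\varphi'+2p'.
\end{equation}

\begin{lemma}\label{lem:zigzag}
Let $t_1<\dots<t_{m+1}=t_1+L$.
Choose an end $A_i$ of each $S(t_i)$, with $A_{m+1}$ and $A_1$ the same point of $B$, and let $\xi_i$ be its first coordinate in the strip.
Suppose that $d_i=|A_{i+1}-A_i|$ exceeds the length of $S(t_i)$ for each $i$.
Then $\xi_{i+1}-\xi_i\ge d_i$ if the two ends lie on the same side of the strip, and $\xi_{i+1}-\xi_i\ge\sqrt{d_i^2-1}$ otherwise.
In particular $L\ge\sum_i\sqrt{d_i^2-1}$.
\end{lemma}

\begin{proof}
Since $f$ is $1$-Lipschitz, it suffices to show $\xi_{i+1}\ge\xi_i$.
This is clear for ends on the same side.
Otherwise $\xi_{i+1}<\xi_i$ would place $A_{i+1}$, in the strip, no farther from $A_i$ than the other end of the ruling at $t_i$.
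This contradicts the assumption on $d_i$.
\end{proof}

\subsection{Two-layer links}\

All links are oriented.
A {\it move\/} is a birth, a death or an oriented band move.
Smoothing a crossing takes one move and changing it takes two.

Fix $k\ge2$.
Our links and diagrams will depend on an index $n$, and {\it bounded\/} means bounded independently of $n$.
Two links are {\it equivalent}, written $J\sim J'$, if they differ by boundedly many moves.
A link is {\it small\/} if it is equivalent to a split union of boundedly many links of bridge index at most $k-1$.
A {\it closure\/} of a tangle diagram in a disc is obtained by joining its ends outside the disc with boundedly many crossings.

\begin{definition}
Let $\Delta$ be a disc with boundedly many signed {\it marked points}.
A {\it system\/} is a bounded family of disjoint oriented arcs in $\Delta$ such that one arc ends at each positive point, one arc starts at each negative point, and all other ends lie on $\partial\Delta$.
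Drawing a system $\cA$ over the reverse of a system $\cB$ gives a tangle.
Its closure $[\cA,\cB]$ is a {\it two-layer link}.
\end{definition}

The closure of a braid is a two-layer link with one marked point for each strand, signed by the direction of the strand.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] Suppose that a link diagram meets the boundaries of boundedly many disjoint discs boundedly often, and has boundedly many crossings and components outside them.
Then the link is equivalent to the split union of closures of the tangles in the discs.
In particular all closures of a tangle are equivalent.
\item[(b)] Deleting an arc with both ends on $\partial\Delta$ from $\cA$ or $\cB$ gives an equivalent link.
If each sign occurs at most $k-1$ times, then $[\cA,\cB]$ is small.
\item[(c)] $[\cA,\cB]\sim[\cA,\cC]\sqcup[\cC,\cB]$ for every system $\cC$.
\item[(d)] Suppose that each sign occurs at most $k$ times.
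Let $\alpha\subset\cA$ and $\beta\subset\cB$ be subfamilies that do not cross, each containing a marked point of every sign that occurs $k$ times.
Then $[\cA,\cB]$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Smooth the outside crossings.
Near each boundary circle, repeatedly join two adjacent strands of opposite orientation by a band.
Then cap off the circles left outside.

(b) Such an arc is an overpass or an underpass, so it can be rerouted outside $\Delta$.
Delete all such arcs.
Join oppositely oriented ends of $\cA$ by disjoint overpasses as long as possible, and ends of $\cB$ by disjoint underpasses.
The remaining ends can be joined without crossings, each end of $\cA$ to an end of $\cB$.
This closure has as many overpasses as there are points of the more frequent sign.

(c) Place $[\cA,\cC]$ above $[\cC,\cB]$.
Perform a band move between the two copies of each arc of $\cC$, and apply (a).

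(d) There are finitely many configurations of $\alpha$, $\beta$ and the marked points up to homeomorphism.
So there are systems $\cC\supset\alpha$ and $\cC'\supset\beta$ that cross boundedly often.
By (c), $[\cA,\cB]\sim[\cA,\cC]\sqcup[\cC',\cB]$.
In $[\cA,\cC]$ the arcs of $\alpha$ occur in both layers.
They form split unknots or trivial arcs at the boundary and can be removed, after which (b) applies.
The same holds for $[\cC',\cB]$.
\end{proof}

In the next two lemmas the diagram in $\Delta$ is divided into boundedly many {\it free\/} and {\it active\/} arcs.
The free arcs are disjoint and have no crossings, and each marked point lies on a free arc of its own.
Let $E$ be the set of ends of free arcs in the interior of $\Delta$.

A {\it fence\/} is a regular neighborhood of a properly embedded arc.
Given disjoint fences, a {\it column\/} is a component of their complement together with the adjacent fences.
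For a column $\Pi$, keep the marked points whose free arcs lie in the interior of $\Pi$, and follow the diagram from them in both directions until it reaches $\partial\Pi$.
This gives a two-layer link $[\cA_\Pi,\cB_\Pi]$.

\begin{lemma}\label{lem:columns}
Suppose that boundedly many disjoint fences avoid $E$ and the marked points, and that the active arcs cross them from side to side boundedly often.
Then $[\cA,\cB]\sim\bigsqcup_\Pi[\cA_\Pi,\cB_\Pi]$.
\end{lemma}

\begin{proof}
Redraw the arcs inside each fence, keeping their ends.
We can arrange that arcs returning to the same side avoid the midline, that the others are chords meeting it once, and that disjoint arcs stay disjoint.
The link does not change, because the over-arcs, free arcs and under-arcs lie in three separate layers there.

Let $G$ be the union of $\partial\Delta$, the midlines, and the free arcs that meet one of these.
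It is connected, so its complementary regions are open discs.
The active arcs meet $G$ boundedly often, and only boundedly many regions meet the diagram.
Shrink these regions slightly and apply Lemma~\ref{lem:basic}(a).
By Lemma~\ref{lem:basic}(b) we may discard the arcs that do not end at marked points.
The same discs decompose the links $[\cA_\Pi,\cB_\Pi]$ into the same tangles.
\end{proof}

\begin{lemma}\label{lem:two}
Let $\Lambda^+$ and $\Lambda^-$ be two bounded families of disjoint properly embedded arcs in $\Delta\setminus E$.
Suppose that the geometric intersection numbers in $\Delta\setminus E$ of $\Lambda^+$ with $\Lambda^-$, of $\Lambda^+$ with the active arcs of $\cA$, and of $\Lambda^-$ with the active arcs of $\cB$ are bounded.
Suppose that no component of $\Delta\setminus\Lambda^+$ or $\Delta\setminus\Lambda^-$ contains both ends of each of $k$ free arcs carrying marked points of one sign.
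Then $[\cA,\cB]$ is small.
\end{lemma}

\begin{proof}
Put all arcs in pairwise minimal position, fixing $E$ and $\partial\Delta$ (see~\cite[\S1.2]{FM}).
Disjoint arcs stay disjoint.
Neither the link nor the partitions of $E$ by $\Lambda^\pm$ change.

Choose a connected graph $Y$ with boundedly many edges that contains $\partial\Delta$, $\Lambda^\pm$ and $E$.
Join the free arcs to $\partial\Delta$ one at a time, each time by a shortest path in $Y$ from the part already joined to a new free arc.
The result is a forest hanging from $\partial\Delta$.
Let $\cC$ be a system whose arcs run from the marked points to $\partial\Delta$ in parallel lanes along the contour of this forest.

The arcs of $\cC$ consist of boundedly many stretches.
Those parallel to free arcs cross nothing, and we declare them free.
The others follow paths in $Y$ or turn around points of $E$.
They meet $\Lambda^\pm$ boundedly often, and we declare them active.
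In $[\cA,\cC]$, push each marked point along the unused part of its old free arc, so that its new free arc follows the old one from end to end.
Lemma~\ref{lem:columns}, with thin fences around $\Lambda^+$, and Lemma~\ref{lem:basic}(b) show that $[\cA,\cC]$ is small.
Using $\Lambda^-$, so is $[\cC,\cB]$.
Now apply Lemma~\ref{lem:basic}(c).
\end{proof}

\section{Construction}\label{sec:construction}

We fold each bridge into a narrow fan, and let accordions carry the ribbon from the overpasses to the underpasses.

\begin{proposition}\label{prop:upper}
Every knot satisfies $\Rib(K)\le2\sqrt3\,b(K)$.
\end{proposition}

\begin{proof}
Let $b=b(K)$ and $\varepsilon>0$.
Choose $\eta>0$ with $(1+\varepsilon)\sec\eta<1+2\varepsilon$.

\step{I} Preparing a diagram.

Draw a polygonal diagram of $K$ in the $(\psi,z)$-plane with $b$ overpasses, $b$ underpasses and no edge parallel to the $z$-axis.
Arrange that their $2b$ common ends lie on the $z$-axis, with overpasses leaving upward and underpasses downward.
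Compress the $\psi$-direction until $\psi$ has total variation less than $\eta$ on each arc.
Then replace a very short piece at each end of each arc by a narrow zigzag that is monotone in $z$.
We do this so that the arc is parametrized by $\varphi\in[-\pi/3,\pi/3]$ with $|d\psi/d\varphi|=1$, and its unchanged part is traversed while $|\varphi|<\eta$.

\step{II} Folding.

Divide a strip of width $1+2\varepsilon$ into isosceles triangles with apex angle $2\pi/3$, and close it up after $2b$ triangles.
Assign the overpasses and underpasses to them in their order along $K$.
Put $A^\pm=(0,\pm(1+2\varepsilon))$.
In the triangle of an overpass, consider the ray from the apex at angle $\varphi$ to the altitude.
Send it isometrically to the ray from $A^+$ at angle $\psi(\varphi)$ to the downward direction, and give it the constant value $z(\varphi)$.
For underpasses use the mirror image of this rule, with $A^-$.

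The map is piecewise isometric because $|d\psi/d\varphi|=1$.
The two rules agree on the legs of the triangles, which have length $2+4\varepsilon=|A^+-A^-|$.
Trim a margin of width $\varepsilon$ from each side of the strip.
This removes the apexes and makes the fold lines disjoint.
The length is $2\sqrt3\,b(1+2\varepsilon)$.

\step{III} The ribbon is embedded and represents $K$.

Two different rulings of overpasses have different $(\psi,z)$, so they are disjoint in $\R^3$.
The same holds for underpasses.
By the choice of $\eta$, the rulings of the unchanged parts lie in $y>0$ for overpasses and in $y<0$ for underpasses.

The rulings of the zigzag of an overpass at an end $e$ lie as close to the $y$-axis as we like, with $z$ slightly above $z(e)$.
At such values of $z$ the underpasses have $|\psi|$ bounded away from zero.
Their rulings then stay a definite distance from the $y$-axis, because the apex was trimmed off.
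The zigzags of underpasses are treated in the same way, so $(f,z)$ is an embedding.

Finally, the core is isotopic in the ribbon to a curve made of the overpasses in the plane $y=1/2$, the underpasses in the plane $y=-1/2$, and $2b$ parallel segments.
Replacing $z$ by $-z$ if necessary, this curve represents $K$.
\end{proof}

\section{Limits of folded ribbons}\label{sec:limit}

Let $f_n$ be folded ribbons of lengths $L_n<2\sqrt3\,k$ representing knots $K_n$.
Our goal in this section and the next is to find a small subsequence of $(K_n)$.

Suppose that some ruling is longer than $4L_n$.
Then its perpendicular bisector meets every ruling, so $K_n$ is isotopic into a plane and is trivial.
We may therefore assume that all rulings have length at most $4L_n$.
After translations and passing to a subsequence, the ribbons are all annuli or all M\"obius bands, and $f_n$, $p_n$, $q_n$ converge locally uniformly.
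The limit is a $1$-Lipschitz map that is isometric on its rulings, with period $L\le2\sqrt3\,k$.
Lemma~\ref{lem:zigzag} holds for it.

Let $\delta_0<1/200$, and choose $\delta,\delta'$ at random in $[\delta_0,2\delta_0]$.
The lines $x\in(2\mathbb Z+1)\delta'$ and $y\in(2\mathbb Z+1)\delta$ form a {\it grid}, which divides the plane into open rectangular {\it cells}.

\begin{definition}
A {\it pass\/} of $f_n$ through a cell $R$ is a time interval $[s,t]$ with two properties.
The closed cell contains $P(s)$ and $Q(t)$, or $Q(s)$ and $P(t)$.
The rulings at the times strictly between meet $R$ and have no end in its closure.
\end{definition}

Passes last longer than $1/4$, and passes through one cell have disjoint interiors.
So there are boundedly many in a period, and along a subsequence they converge.
A pass is {\it straight\/} if all its limit rulings lie on one line.
In that case its first and last rulings extend to opposite sides of the cell, which gives the pass a {\it direction\/} along the line.

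\begin{lemma}\label{lem:grid}
For almost every grid, along a subsequence, $K_n$ is equivalent to a split union of closures of boundedly many braids.
If a braid has more than one strand, then its strands correspond to different straight passes through one cell along one line, and they have the directions of these passes.
\end{lemma}

\begin{proof}
\step{I} Choosing the grid and the jumps.

Let $N_n(a)$ be the number of points of $B$ that $f_n$ maps to $a$.
Then $\int N_n=L_n$.
By Fatou's lemma, for almost every grid there is a subsequence on which the sum of $N_n$ over the vertices and its integral over the grid lines are bounded.
Almost every grid is also in general position with respect to all $f_n$ and to the lines $\ell(r)$ of the limit rulings at rational times $r$.
In particular no vertex lies on a line $\ell(r)$, and no two distinct lines $\ell(r)$ meet on a grid line.

Choose distinct rational times $r$ inside the limit passes, one for each.
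If the pass is not straight, choose $r$ so that $\ell(r)$ differs from all other chosen lines.
For large $n$ the ruling at time $r$ crosses the cell in a chord, which we call a {\it jump}.
If $B$ is a M\"obius band whose rulings all meet a cell having no pass, we also treat a whole period as a pass through that cell.
It is not straight, since the rulings reverse direction.

Subdivide the grid so that each edge contains the limit ends of jumps from at most one line.
The new vertices may depend on $n$.
By the bound on the integral, they can be taken in any prescribed intervals with $N_n$ bounded at them.
A {\it wall\/} is the product of an edge with the $z$-axis.

\step{II} Moving the knot into the walls and jumps.

Let $Z\subset B$ be the union of the jumps and the preimage of the grid.
A path in $B\setminus Z$ maps into one cell.
If it crossed the strip from side to side, or were a one-sided loop, its times would contain a pass and it would meet a jump.
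By duality, $Z$ therefore contains a simple closed curve that is nonzero in $H_1(B;\mathbb Z_2)$.
This curve is isotopic to the core, and we use it as $K_n$.

For a straight pass there is a path across the strip that meets $Z$ only in its jump.
So $K_n$ contains that jump.
It runs from the side of the end that reaches the cell last to the side of the end that was there first, that is, in the direction of the pass.

\step{III} The braids.

The knot passes over the vertices boundedly often.
So it meets each wall in boundedly many disjoint arcs, which end on the boundary of the wall or at ends of jumps.
Such families fall into finitely many types.
Hence a homeomorphism of the wall, fixed on its boundary, makes the arcs polygonal with boundedly many edges.
Extend it to an isotopy supported in a thin collar.
This inserts a braid into the jumps on each side of the wall.
Outside these braids the diagram has boundedly many crossings, because jumps project to straight segments.
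Apply Lemma~\ref{lem:basic}(a).
The strands of each braid have the same limit line, so a jump of a pass that is not straight is alone in its braid.
\end{proof}

\begin{definition}
An annular folded ribbon of length $L$ is a {\it $\rho$-needle\/} if we can choose Euclidean coordinates $(x,y)$, the labels $P,Q$ of its two sides, and times $t_1<\dots<t_{2k}<t_1+L$ as follows.
Both ends of each $S(t_i)$ have $|x|\le\rho$.
The $y$-coordinates of $P(t_i)$ and $Q(t_i)$ are within $\rho^2$ of $1$ and $0$ for odd $i$, and within $\rho^2$ of $0$ and $-1$ for even $i$.
\end{definition}

\begin{lemma}\label{lem:needle}
If no subsequence of $(K_n)$ is small, then $f_n$ is a $\rho_n$-needle for some $\rho_n\to0$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:grid} and~\ref{lem:basic}(b), for every $\delta_0$ the limit ribbon has $k$ straight passes through one cell, along one line and in one direction.
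Take their first and last rulings, and let $\delta_0\to0$.
We obtain $2k$ rulings of the limit that lie on one line, have an end at a common point, and extend alternately to its two sides.
Their other ends are successively at distance at least $2$.
Lemma~\ref{lem:zigzag} gives $L\ge2\sqrt3\,k$, so equality holds.
Hence these rulings have length $1$, and their other ends alternate between the two sides of the strip.
In particular $B$ is an annulus, and the claim follows by convergence.
\end{proof}

\section{A lower bound of ribbonlength}\label{sec:lower}

Assume that no subsequence of $(K_n)$ is small.
The infimum $\rho_n^*$ of the $\rho$ for which $f_n$ is a $\rho$-needle tends to zero.
It is positive by Lemma~\ref{lem:zigzag}, because $L_n<2\sqrt3\,k$.
Choose coordinates and times that make $f_n$ a $\rho$-needle with $\rho=\rho_n\le2\rho_n^*$, and pass to a limit again.
We will reach a contradiction by finding a better needle.

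Call the $y$-axis the {\it axis}, and call $I_i=[t_i-\frac1{10},t_i+\frac1{10}]$ a {\it window}.
For $s\in I_i$ the {\it far end\/} of $S(s)$ is $P(s)$ if $i$ is odd and $Q(s)$ if $i$ is even.
The other end is the {\it near end}.
Let $A_i$ be the far end at $t_i$.
Let $r(s)$ be the $y$-coordinate of the near end for odd $i$, and its negative for even $i$.
We measure $\psi$ from the vertical, positive when the near end is to the right of the far end.

\begin{lemma}\label{lem:estimates}
The following hold for large $n$ and $s\in I_i$.
\begin{enumerate}
\item[(a)] The far end is within $O(\rho^2)$ of $A_i$, and $|\tan\varphi(s)|=2|s-t_i|+O(\rho)$.
\item[(b)] $r(s)\le O\big(\rho(\rho+|\psi(s)|)\big)$.
If also $r(s)\ge-O\big(\rho(\rho+|\psi(s)|)\big)$, then the total variation of $\psi$ between $t_i$ and $s$ is $|\psi(s)|+O(\rho)$.
\item[(c)] There is a constant $M$ such that, between any two consecutive windows, some ruling meets $y=0$ at a point with $|x|\le M\rho$.
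\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry let $i$ be odd and $s\ge t_i$.
Lemma~\ref{lem:zigzag} gives $\xi_{j+1}-\xi_j\ge\sqrt3-O(\rho^2)$ for all $j$.
These numbers sum to $L_n<2\sqrt3\,k$, so each equals $\sqrt3+O(\rho^2)$.
Both $\varphi(t_i)$ and $\psi(t_i)$ are $O(\rho)$.
By \eqref{eq:turn}, $|\varphi|$ and $|\psi|$ are at most $1/4$ on the window.

(a) Put $\mu=p(s)-p(t_i)$, so $0\le\mu\le1/5$.
The vertical speed of $P$ is at most $(|\varphi|+|\psi|)p'\le p'/2$.
Therefore
$$2-2\rho^2-\frac\mu2\le|P(s)-A_{i+1}|\le\sqrt{1+(\xi_{i+1}-\xi_i-\mu)^2}\le2+O(\rho^2)-\frac45\mu .$$
Hence $\mu=O(\rho^2)$.
The second claim follows from $\tan\varphi=2(s-p(s))$.

(b) Let $V$ be the total variation.
By \eqref{eq:turn} and (a),
$$|\psi(s)|-O(\rho)\le V\le|\varphi(s)|+O(\rho).$$
Moreover
$$r(s)=1-\frac{\cos\psi}{\cos\varphi}+O(\rho^2)=\lambda(\psi^2-\varphi^2)+O(\rho^2)$$
with $\frac13\le\lambda\le\frac23$.
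This gives the upper bound on $r(s)$.
The assumed lower bound gives $|\varphi|\le|\psi|+O(\rho)$, and so $V=|\psi|+O(\rho)$.

(c) The segment of the strip from $A_i$ to $A_{i+1}$ has length $2+O(\rho^2)$.
So its image meets $y=0$ at a point with $|x|=O(\rho)$.
By the proof of (a), the segment meets the rulings of the two windows only near its ends.
\end{proof}

In the limit, the segment from $A_i$ to $A_{i+1}$ is mapped isometrically onto the part of the axis between $(0,1)$ and $(0,-1)$.
We call it a {\it diagonal}.
A limit ruling is {\it conical\/} if it shares an end with a diagonal in the strip.
The rulings in the windows are conical.
Between two windows the non-conical rulings form an open interval, possibly empty, and they cross the diagonal at distinct interior points.

By the law of cosines, a $1$-Lipschitz map that is isometric on two crossing segments preserves their angle.
So no interval of non-conical rulings lies on one line.
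By continuity, the two conical rulings bounding a nonempty interval of non-conical ones do not lie on the axis.

\begin{lemma}\label{lem:axis}
Every straight pass runs along the axis through the cell $R_0$ containing the origin.
It lies in some $[t_i,t_{i+1}]$ and contains all times between the two windows.
There is at most one for each $i$, and its direction depends only on the parity of $i$.
\end{lemma}

\begin{proof}
The rulings of a straight pass are conical.
They cannot all share one end, because both $P$ and $Q$ visit the cell.
So one of them is a diagonal, and the line is the axis.
Each ruling of the pass then contains the origin, with $P$ above it and $Q$ below it.
Thus the cell is $R_0$.
The times $t_i$ are not inside the pass, since their near ends lie in $R_0$.
A conical ruling on the axis with an end in $\overline{R_0}$ has length at most $1+\delta<1.01$, whereas conical rulings outside the windows have length at least $\sqrt{1.04}$.
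So the pass begins and ends in consecutive windows, and the other claims follow.
\end{proof}

\begin{proposition}\label{prop:small}
Some subsequence of $(K_n)$ is small.
\end{proposition}

\begin{proof}
We keep the assumption and notation above, fix a grid as in Lemma~\ref{lem:grid}, and take $n$ large.

\step{I} The link along the axis.

By Lemma~\ref{lem:axis}, all braids have one strand except those formed by the jumps along the axis.
Choose $\omega>0$ so small that the two segments $|x|\le3\omega$, $y=\pm\delta$ have the following properties.
They lie in the sides of $R_0$ and contain no limit end of another jump.
They miss the limit rulings that bound non-conical intervals.
In each $[t_i,t_{i+1}]$ without a straight pass, some limit ruling misses both.
The last condition can be met because such an interval contains a conical ruling off the axis.

Take the edges of the subdivided grid that cross the axis at $y=\pm\delta$ to have their ends in $\omega<|x|<2\omega$.
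Leave the arcs of $K_n$ in these two walls unchanged.
After boundedly many crossing changes, the other jumps can be pulled off the rectangle between the two edges.
Then Lemma~\ref{lem:basic} shows that $K_n$ is equivalent to the split union of a small link and $[\cA,\cB]$.
Here $\cA$ and $\cB$ are the arcs in the upper and lower walls that end at jumps along the axis, and these jumps are the marked points.

Each of these arcs is parametrized by a time interval.
From a jump, the arc of $\cA$ heads toward the adjacent odd window and the arc of $\cB$ toward the even one, since the other directions end on the boundary of the ribbon.
By the choice of $\omega$, only the jump times belong to both systems.
Also the limit rulings at all times of $\cA$ and $\cB$ are conical, so the rulings of $f_n$ have $|dx/dy|\le4\omega$.

The tangent field of these rulings in $\R^3$, normalized by $dy=1$, is Lipschitz.
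Extend it to a Lipschitz field on the slab $|y|\le\delta$, with $dy=1$ and $|dx|\le4\omega$, and project along its flow to the plane $y=0$.
Each ruling projects to a point $\gamma(t)$, whose $x$-coordinate we call $X(t)$.
We have drawn $[\cA,\cB]$ in a large rectangle $\Delta$ of this plane.
The ends of the arcs are continued to $\partial\Delta$ within $|x|>\omega/2$.

A ruling that spans the slab fills its flow line and takes part in no crossing.
This applies to all times outside the windows and to the ends of the windows.
So a crossing $\gamma(s)=\gamma(t)$ has $s$ in an odd window, $t$ in an even window, and
\begin{equation}\label{eq:cross}
r(s)+r(t)>0 .
\end{equation}
By Lemma~\ref{lem:estimates}, for $s\in I_i$ we have
\begin{equation}\label{eq:X}
X(s)=x(A_i)+\tan\psi(s)+O\big(\rho(\rho+|\psi(s)|)\big).
\end{equation}
Thus $|\psi(t)|\le2|\psi(s)|+O(\rho)$ at a crossing, and conversely.
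By \eqref{eq:cross}, the second part of Lemma~\ref{lem:estimates}(b) applies at every crossing time.

\step{II} Narrow columns.

In each window take the smallest interval containing $[t_i-\rho,t_i+\rho]$ and all crossing times, and declare the corresponding part of the diagram active.
Also declare active the maximal subarcs in $|x|\ge\omega/4$ that reach $|x|\ge\omega/2$.
There are boundedly many of these, since the point where a ruling meets its wall moves at bounded speed and lies within $\omega/20$ of $X$.
The rest of the diagram is free.
At a crossing time the near end lies in $R_0$.
So each straight pass lies in a free arc, which contains its marked point and all times between two windows.

Let $\eta>0$ be a small constant, to be fixed in Step IV.
Choose boundedly many fences of the form $a\le x\le a+c\rho$, where $c>0$ depends on $\eta$.
We arrange that the outermost two lie in $M\rho<|x|<2M\rho$ and that the columns between them have width at most $\eta\rho$.
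The fences avoid the marked points, the ends of free arcs, and the images of the ends of the windows.

By \eqref{eq:X}, a crossing of a fence from side to side within a window takes place while $|\psi|\le M'\rho$, for a constant $M'$, and it changes $\psi$ by at least $c\rho/2$.
At either end $s$ of the active interval of $I_i$, the variation of $\psi$ from $t_i$ to $s$ is $|\psi(s)|+O(\rho)$.
At least $|\psi(s)|-M'\rho$ of it comes after the last time at which $|\psi|\le M'\rho$.
So only $O(\rho)$ comes before, and the active arcs cross the fences boundedly often.

Lemma~\ref{lem:columns} gives $[\cA,\cB]\sim\bigsqcup_\Pi[\cA_\Pi,\cB_\Pi]$.
By Lemma~\ref{lem:estimates}(c) the two outer columns keep no marked point.

\step{III} One column.

Let $\Pi$ be an inner column, and continue the ends of $\cA_\Pi$ and $\cB_\Pi$ horizontally to $\partial\Delta$.
We show that $[\cA_\Pi,\cB_\Pi]$ is small unless both of the following hold.
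From here on the constants in $O(\cdot)$ do not depend on $\eta$.
\begin{enumerate}
\item[(i)] Every odd window has a crossing in $\Pi$ with every even window.
\item[(ii)] Some line $\ell^*$ meets $y=0$ within the $x$-range of $\Pi$ and passes within $O(\eta\rho)$ of every $A_i$.
\end{enumerate}

Suppose that (i) fails for $I_i$ and $I_j$.
Let $\alpha$ consist of the arcs of $\cA_\Pi$ ending at the marked points next to $I_i$, and let $\beta$ consist of the arcs of $\cB_\Pi$ ending at those next to $I_j$.
If a sign occurs $k$ times, then it occurs next to every window.
So Lemma~\ref{lem:basic}(d) applies.

For (ii) we divide the diagram of $[\cA_\Pi,\cB_\Pi]$ anew.
The free arcs are now the arcs between two windows that carry the kept marked points, and the arcs that run from the end of a window to $\partial\Delta$ without meeting a kept marked point.
Then $E$ consists of ends of windows, whose rulings span the slab.
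Each active arc is part of a window, possibly continued horizontally.

By Lemma~\ref{lem:estimates}(a), a ruling of an odd window $I_i$ that projects into $\Pi$ meets $y=\delta$ at
$$x=(1-\delta)X+\delta\,x(A_i)+O(\rho^2).$$
These values lie in an open interval $W_i$ of length $2\eta\rho$.
In the plane $y=\delta$ take the lines parallel to the $z$-axis through the ends of the components of $\bigcup W_i$, chosen to avoid the rulings through $E$.
Let $\Lambda^+$ be their projections to $\Delta$.
Define $\Lambda^-$ in the same way from the even windows and $y=-\delta$.

The rulings through $E$ project to straight segments in the $(x,y)$-plane, so any two cross there at most once.
Hence the flow induces a braid of bounded length on $E$, and $\Lambda^+$ and $\Lambda^-$ have bounded intersection number in $\Delta\setminus E$.

The part of an active arc of $\cA_\Pi$ that lies in a window misses $\Lambda^+$.
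To treat its horizontal continuation, add the flow line through its exit point from $\Pi$ to the braid between $y=0$ and $y=\delta$.
This flow line is a ruling except where $y=O(\rho^2)$, and there the fence keeps it at horizontal distance at least $c\rho/2$ from the other strands.
So the braid still has bounded length.
The continuation is therefore homotopic in $\Delta\setminus E$ to an arc that meets $\Lambda^+$ boundedly often.
The same holds for $\cB_\Pi$ and $\Lambda^-$.

By Lemma~\ref{lem:two}, the link is small unless one component of $\Delta\setminus\Lambda^+$, say, contains both ends of $k$ free arcs carrying marked points of one sign.
These $2k$ ends include an end of every window.
The component contains an end of an odd window, so it corresponds to a component of $\bigcup W_i$.
The $2k$ rulings thus meet $y=0$ in an interval of length $\eta\rho$ and $y=\delta$ in an interval of length $2k\eta\rho$.
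Each passes within $O(\rho^2)$ of its point $A_i$, which gives (ii).

\step{IV} A better needle.

Suppose that (i) and (ii) hold.
The line $\ell^*$ makes an angle $O(\rho)$ with the axis.
Among the crossing times of $I_i$ in $\Pi$, let $s_i$ maximize $r$.
By \eqref{eq:cross} and Lemma~\ref{lem:estimates}(b), $r(s_i)=O(\rho^2)$.
So both ends of $S(s_i)$ lie within $O(\eta\rho)$ of $\ell^*$.
By (i), $r(s_i)+r(s_j)>0$ whenever $i$ is odd and $j$ is even.
Hence some line $y=y_0$ lies below all the near ends with odd index and above all those with even index.

Take new coordinates $(x',y')$ with $\ell^*$ as the axis and with the origin on $y=y_0$.
At the near ends, $y'=y-y_0+O(\eta\rho^2)$.
Each $S(s_i)$ has length at least $1$, so its extent in $y'$ is at least $1-O(\eta^2\rho^2)$.
Its far end therefore has $|y'|=1+e_i$ with $e_i\ge-O(\eta\rho^2)$.
Lemma~\ref{lem:zigzag} gives
$$2\sqrt3\,k>L_n\ge\sum_{i=1}^{2k}\sqrt{(2+e_i+e_{i+1})^2-1},$$
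so $e_i=O(\eta\rho^2)$ for every $i$.
It follows that the near ends have $|y'|=O(\eta\rho^2)$ as well.
Thus the times $s_i$ make $f_n$ an $O(\sqrt\eta\,\rho)$-needle.
For a sufficiently small $\eta$ this contradicts $\rho\le2\rho_n^*$.

With this $\eta$, conditions (i) and (ii) never hold together.
Every column link is then small, and so is $K_n$ along our subsequence.
This contradicts the assumption and proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
If there is no such constant, choose knots $K_n$ with $\Rib(K_n)<2\sqrt3\,k$ whose distance from all such connected sums tends to infinity.
By Proposition~\ref{prop:small} we may assume that they are small.
A link in bridge position with at most $k-1$ bridges becomes a knot with the same number of bridges after at most $k$ band moves.
Indeed, at the bridge sphere we can repeatedly add a half twist between two strands of the same direction on different components.
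Further band moves turn the split union into a connected sum.
Discarding closed components of the resulting cobordism and tubing the others together, we get a connected cobordism of bounded genus.
This is a contradiction.
\end{proof}

\section{Exact values of ribbonlength}\label{sec:exact}

To apply Theorem~\ref{thm:structure} we use the invariant $\Upsilon_K:[0,2]\to\R$ of Ozsv\'ath, Stipsicz and Szab\'o~\cite{OSS}.
It is continuous, is a homomorphism on the concordance group, and satisfies $|\Upsilon_K(t)|\le t\,g_4(K)$, where $g_4$ is the slice genus.
The next lemma is a short consequence of a theorem of Juh\'asz, Miller and Zemke, and we claim no priority for it.
Its analogue for the braid index was raised as a question in~\cite{FK}.

\begin{lemma}\label{lem:upsilon}
If a knot $J$ has bridge index at most $b$, then $\Upsilon_J$ is linear on $[0,2/b]$.
\end{lemma}

\begin{proof}
By~\cite[Corollary~1.9]{JMZ}, $U^{b-1}$ annihilates the torsion submodule of $\mathit{HFK}^-(J)$.
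So the knot Floer complex over $\mathbb F_2[U,V]$ has a homogeneous basis $x_0,x_j,y_j$ in which $\partial=\partial_0+\partial_1$ has the following form.
The part $\partial_1$ is divisible by $V$, while $\partial_0y_j=U^{m_j}x_j$ with $m_j\le b-1$, and $\partial_0$ kills the other generators.

The complex of~\cite{OSS} is obtained by substituting $U=v^t$ and $V=v^{2-t}$, where $v$ has grading $-1$.
The value $\Upsilon_J(t)$ is the largest grading of a homogeneous non-torsion class, and the grading of $x_0$ is an affine function of $t$.

Let $0<t<2/b$, so that $m_jt<2-t$.
Invert $v$, and let $H$ send $x_j$ to $v^{-m_jt}y_j$ and kill the other generators.
Then $H\partial_1$ and $\partial_1H$ are divisible by a positive power of $v$.
Let $\iota$ and $\pi$ be the inclusion of the span of $x_0$ and the projection onto it.
By the homological perturbation lemma, $\sum_i(H\partial_1)^i\iota$ and $\pi\sum_i(\partial_1H)^i$ are inverse homotopy equivalences once $v$ is inverted.
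They preserve gradings and involve no negative powers of $v$.
Hence $\Upsilon_J(t)$ is the grading of $x_0$.
\end{proof}

Define
$$D_k(K)=(k-1)\,\Upsilon_K\Big(\frac2{k-1}\Big)-k\,\Upsilon_K\Big(\frac2k\Big).$$
This is a concordance homomorphism with $|D_k|\le4g_4$.
By Lemma~\ref{lem:upsilon} it vanishes on knots of bridge index at most $k-1$.
So Theorem~\ref{thm:structure} and Proposition~\ref{prop:upper} give
\begin{equation}\label{eq:criterion}
b(K)\le k\ \text{ and }\ |D_k(K)|>4C_k\quad\Longrightarrow\quad\Rib(K)=2\sqrt3\,k .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) By~\cite[Propositions~2.1 and~2.2]{FK},
$$\Upsilon_{T(p,p+1)}(t)=-i(i+1)-\tfrac12p(p-1-2i)t\quad\text{for }\tfrac{2i}p\le t\le\tfrac{2i+2}p,$$
and $\Upsilon_{T(p,q)}=\Upsilon_{T(p,q-p)}+\Upsilon_{T(p,p+1)}$ for coprime $q>p$.
The first formula gives $D_p(T(p,p+1))=2$.
For $0<r<p$ the knot $T(p,r)$ has bridge index at most $p-1$, so the second gives
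$$D_p(T(p,q))=2\lfloor q/p\rfloor .$$
Now apply \eqref{eq:criterion} with $k=p$.

(2) A connected sum of knots of bridge index $1$ is trivial.
So Theorem~\ref{thm:structure} shows that $\Rib(K)\ge4\sqrt3$ whenever $g_4(K)>C_2$.
For two-bridge knots, Proposition~\ref{prop:upper} gives the reverse inequality.

(3) Reveal first the word with its signs erased.
It determines whether the plat is a knot, and also which strands have the same direction.
Its permutation becomes equidistributed among those of the right parity, and both parities give knots.
So the plat is a knot with probability bounded away from zero, and the conditioning does not affect events whose probability tends to zero.

Let $h=3k$ and $w=(\sigma_1\cdots\sigma_{k-1})^{kh}$.
Call an occurrence of $w$ in the unsigned word {\it good\/} if its $k$ strands have the same direction.
Concatenate the words $u\,w\,\bar u$, where $u$ runs through words representing all permutations and $\bar u$ is $u$ read backward.
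Every occurrence of this fixed word contains a good occurrence of $w$.
So for each $N$, with probability tending to $1$, we find $N$ disjoint good occurrences in each of which all signs agree.
Condition on everything except these $N$ common signs, which are independent and uniform.

Let $K_0$ be the knot obtained by deleting one such block.
With $k$ band moves the block splits off as the torus link $T(k,\pm kh)$, and $k$ more turn this link into a summand $T(k,\pm(kh+1))$.
Hence
$$|D_k(K)-D_k(K_0)\mp2h|\le4k .$$
Changing one sign from $-$ to $+$ therefore raises $D_k$ by at least $4k$.
So the sign vectors with $|D_k(K)|\le4C_k$ contain only chains of bounded length.
By Erd\H os's extension of Sperner's theorem~\cite{E}, they have probability $O(N^{-1/2})$.
Since $N$ is arbitrary and $b(K)\le k$, the result follows from \eqref{eq:criterion}.
\end{proof}

\end{document}
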